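\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{satz}{Theorem}[section]
\newtheorem{lemma}[satz]{Lemma}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[satz]{Definition}
\newtheorem{ex}[satz]{Example}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cb}[1]{\lVert#1\rVert_{\mathrm{cb}}}
\newcommand{\sch}[1]{\lVert#1\rVert_{\mathrm{S}}}
\newcommand{\rn}[1]{\lVert#1\rVert_{R}}
\newcommand{\K}{\mathrm K}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lk}{\langle}
\newcommand{\rk}{\rangle}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
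\DeclareMathOperator{\supp}{supp}

\title[Baum--Connes and Herz--Schur multipliers]{The Baum--Connes conjecture and almost invariant Herz--Schur multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L80, 19K35, 43A22, 20F67}
\keywords{Baum--Connes conjecture, Herz--Schur multiplier, relatively hyperbolic group, twisted groupoid $\mathrm C^*$-algebra}

\begin{document}

\begin{abstract}
We prove that a countable group satisfies the Baum--Connes conjecture with coefficients if it carries finitely supported functions which equal one at the identity and are almost translation invariant in the Herz--Schur norm. The criterion covers all $M_3$-weakly amenable groups, all finitely generated groups that are hyperbolic relative to amenable subgroups, and all groups measure equivalent to finite products of these. It gives a short proof of Lafforgue's theorem on hyperbolic groups. For the ample transformation groupoids of all these groups, twisted $\K$-theory is invariant under homotopies of twists.
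\end{abstract}

\maketitle

\section{Introduction}
Most general methods for computing the $\K$-theory of a twisted groupoid $\mathrm C^*$-algebra pass through the Baum--Connes conjecture. A typical example is B\"onicke's theorem \cite{Bon} that homotopic twists over an ample groupoid give isomorphic $\K$-theory groups, which extends work of Echterhoff, L\"uck, Phillips and Walters \cite{ELPW} and of Gillaspy \cite{Gil}. The twist is traded for an action on a bundle of compact operators, so the theorem assumes the conjecture \emph{with coefficients}. For a countable group $\Gamma$ this is the statement that the assembly map
$$\mu_B:\K_*^{\mathrm{top}}(\Gamma;B)\rightarrow \K_*(B\rtimes_r\Gamma)$$
is bijective for every separable $\Gamma$-algebra $B$. The reach of such methods is therefore decided by our ability to verify this statement.

It fails in general \cite{HLS}, and a counterexample with $B=\CC$ has recently been given \cite{OAI}. It holds for groups and groupoids with the Haagerup property by the theorems of Higson--Kasparov \cite{HK} and Tu \cite{Tu}. In the presence of property (T) the known proofs are long and depend on a specific geometry. They are Lafforgue's proof for hyperbolic groups \cite{Laf} and Julg's for $\mathrm{Sp}(n,1)$ \cite{Jul}. Building on Lafforgue's work, Nishikawa and Petrosyan \cite{NP} used Dehn fillings to treat lattices in rank one Lie groups and many relatively hyperbolic groups, including those with residually finite a-T-menable peripheral subgroups. More is known without coefficients, see for instance \cite{MTY}.

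This article gives an analytic criterion which is compatible with property (T). For a function $m$ on $\Gamma$ write $m_s(g)=m(s^{-1}g)$, and let $\cb{m}$ be its norm as a Herz--Schur multiplier.

\begin{thmx}\label{ThmA}(see Theorem \ref{Thm:BC})
Let $\Gamma$ be a countable group. Suppose that for every finite set $S\subseteq\Gamma$ and every $\varepsilon>0$ there is a finitely supported function $m$ on $\Gamma$ with
$$m(e)=1\quad\text{and}\quad\cb{m_s-m}\leq\varepsilon\ \text{ for all }s\in S.$$
Then $\Gamma$ satisfies the Baum--Connes conjecture with coefficients.
\end{thmx}

We call the hypothesis the \emph{Schur--Reiter property}. With the norm of the Fourier algebra in place of $\cb{\cdot}$ it would characterize amenability. It is a close relative of weak amenability \cite{CH}, and we show that it follows from $M_3$-weak amenability in the sense of \cite{Ver}. We do not know whether it follows from weak amenability alone. Our second result supplies examples.

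\begin{thmx}\label{ThmB}(see Theorem \ref{Thm:Examples})
Let $\Lambda$ be a finite direct product of countable groups, each of which is either $M_3$-weakly amenable, or finitely generated and hyperbolic relative to a finite family of amenable subgroups. Then every countable group that is measure equivalent to $\Lambda$ has the Schur--Reiter property, and hence satisfies the Baum--Connes conjecture with coefficients.
\end{thmx}

For the empty family of subgroups this recovers Lafforgue's theorem for hyperbolic groups, by a proof that does not use \cite{Laf}. To our knowledge the statements on $M_3$-weak amenability, on arbitrary amenable peripheral subgroups and on measure equivalence are all new. We also obtain the conjecture for every discrete subgroup of a product of rank one simple Lie groups with finite centre, including $F_{4(-20)}$. For actions of any of these groups on totally disconnected spaces, the homotopy invariance theorem of \cite{Bon} now holds unconditionally.

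Here is the idea behind Theorem \ref{ThmA}. By an argument of Higson \cite{Hig} and Skandalis--Tu--Yu \cite{STY}, which rests on Tu's theorem, it suffices to show that no $\K$-theory class of $B\rtimes_r\Gamma$ dies in $(B\otimes C(Z))\rtimes_r\Gamma$ when $Z$ is a compact convex $\Gamma$-space. We let the class act on a Koszul complex of bosons and fermions on $\Gamma$, a finite-length relative of the Bott--Dirac operator of \cite{HKT,HK}. A configuration of many bosons has a barycentre in $Z$, and there the class can be contracted. Where there are few bosons, the function $m$ makes the complex acyclic. The price is an error caused by the non-invariance of $m$. The hypothesis says that this error is small after a non-invariant change of the inner product on the fermions. As in the work of Julg and Lafforgue, the reduced crossed product tolerates such a change. The bosons keep their unitary structure, so barycentres remain available.

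Section \ref{Sec:Prelim} collects notation. In Section \ref{Sec:SR} we establish the basic facts about the Schur--Reiter property, and in Section \ref{Sec:Main} we prove Theorem \ref{ThmA}. Section \ref{Sec:RelHyp} verifies the property for relatively hyperbolic groups. Theorem \ref{ThmB} and the consequences for twists are derived in Section \ref{Sec:Appl}.

\section{Preliminaries}\label{Sec:Prelim}
Throughout, $\Gamma$ is a countable discrete group. Inner products are linear in the second variable, tensor products of $\mathrm C^*$-algebras are minimal, and $\ind[\,\cdot\,]$ denotes the indicator of a condition.

\subsection{Schur multipliers}
The \emph{Schur norm} $\sch{k}$ of a kernel $k:\Gamma\times\Gamma\rightarrow\CC$ is the infimum of $\sup_x\norm{\xi(x)}\sup_y\norm{\eta(y)}$ over all factorizations $k(x,y)=\lk\xi(x),\eta(y)\rk$ through a Hilbert space. It is submultiplicative for pointwise products. It equals the norm of entrywise multiplication by $k$ on bounded operators (see \cite[Appendix~D]{BO}), and hence by duality on trace class operators. For $m:\Gamma\rightarrow\CC$ we let $\cb{m}$ be the Schur norm of $(x,y)\mapsto m_x(y)=m(x^{-1}y)$. This norm is translation invariant and is dominated by the norm of the Fourier algebra $A(\Gamma)$. The first part of the next lemma is a device of Ozawa \cite{Oza}.

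\begin{lemma}\label{Lem:Schur}
\begin{enumerate}
\item If $P(x)$ and $Q(y)$ are sets with at most $n$ elements, then the kernel $\ind[P(x)\cap Q(y)\neq\emptyset]$ has Schur norm at most $2^n$.
\item Let kernels $k_\omega$ and functions $p_\omega,q_\omega$ on $\Gamma$ depend measurably on a point $\omega$ of a $\sigma$-finite measure space. If $\sch{k_\omega}\leq C$ for all $\omega$, then
$$\Big\lVert\int p_\omega(x)k_\omega(x,y)q_\omega(y)\,d\omega\Big\rVert_{\mathrm S}\leq C\sup_x\norm{p_\bullet(x)}_{L^2}\sup_y\norm{q_\bullet(y)}_{L^2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel in (1) equals $\sum_{F\neq\emptyset}(-1)^{|F|+1}\ind[F\subseteq P(x)]\,\ind[F\subseteq Q(y)]$. For (2), multiply the kernel entrywise with a rank one matrix $(v(x)w(y))$, where $v,w$ are unit vectors. The result has trace norm at most $C\int\norm{vp_\omega}_2\norm{wq_\omega}_2\,d\omega$. Now apply the Cauchy--Schwarz inequality.
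\end{proof}

\subsection{Koszul complexes}
Put $V=\ell^2(\Gamma)$ and $W=V\oplus\CC\delta_\infty$, where $\Gamma$ acts by left translation and fixes $\delta_\infty$. For $N\geq1$ consider the Hilbert spaces
$$F_k=\Sym^{N-k}W\otimes\ext^kV,\qquad F=\bigoplus_{k=0}^NF_k,$$
with the induced unitary representation $U$ of $\Gamma$. We write $a^*(w),a(w)$ for the usual creation and annihilation operators on symmetric tensors (bosons) and $c^*(v),c(v)$ for those on exterior tensors (fermions). We abbreviate $a_y=a(\delta_y)$ and $c_y=c(\delta_y)$. An operator is \emph{bosonic} if it acts on the symmetric factor only. The symmetric powers have orthonormal bases indexed by occupation numbers, and $n=(n_y)_{y\in\Gamma}$ denotes the occupation numbers of the sites other than $\infty$.

For a bounded operator $J:V\rightarrow W$ define
$$\partial(J)=\sum_{y\in\Gamma}a^*(J\delta_y)\,c_y:F_k\rightarrow F_{k-1}.$$
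The commutation relations give $\partial(J)^2=0$ and
\begin{equation}\label{Eq:Laplace}
\partial(J)\partial(J')^*+\partial(J')^*\partial(J)=\mathbf b(JJ'^*)+\mathbf f(J'^*J),
\end{equation}
where $\mathbf b(T)=\sum T_{ij}a_i^*a_j$ and $\mathbf f(T)=\sum T_{ij}c_i^*c_j$. In particular $\norm{\partial(J)}\leq\sqrt N\norm J$. If $R$ is a positive invertible operator on $V$, then
\begin{equation}\label{Eq:Conj}
\ext(R)c^*(v)\ext(R)^{-1}=c^*(Rv),\qquad \ext(R)c(v)\ext(R)^{-1}=c(R^{-1}v).
\end{equation}

\subsection{Reduced crossed products}\label{Sub:Norm}
Let $B\subseteq\mathcal B(H_B)$ be a unital $\Gamma$-algebra and $A=B\rtimes_r\Gamma$, with canonical unitaries $u_g$. We represent $A$ faithfully on $\ell^2(\Gamma,H_B)$ by $(b\xi)(x)=(x\cdot b)\xi(x)$ and $(u_g\xi)(x)=\xi(xg)$. Put
$$\tilde u_g=U_g\otimes u_g\in\mathcal B(F)\otimes A.$$
For $R$ as above let $\mathbf W_R$ be the operator on $\ell^2(\Gamma,F\otimes H_B)$ that acts at the site $x$ by $\ext(R)U_x$. Define
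$$\rn X=\norm{\mathbf W_RX\mathbf W_R^{-1}},\qquad X\in\mathcal B(F)\otimes A.$$
We use the same formula for operators that change the numbers of bosons or fermions. This is a submultiplicative norm. It is equivalent to the $\mathrm C^*$-norm, with constants depending only on $R$ and $N$.

Conjugation by $\mathbf W_R$ sends $\tilde u_g$ to $1\otimes u_g$. It sends $T\in\mathcal B(F)\otimes B$ to the operator that acts at $x$ by $\ext(R)(x\cdot T)\ext(R)^{-1}$, where $x\cdot T$ refers to the diagonal action. For bosonic $T$ this does not depend on $R$, and $\mathbf W_1$ is unitary. Hence
\begin{equation}\label{Eq:SameNorm}
\rn X=\norm X
\end{equation}
for every $X$ in the $\mathrm C^*$-algebra generated by $B$, the $\tilde u_g$ and the bosonic operators. Conjugation by $\mathbf W_1$ also shows that $f=\sum f_gu_g\mapsto\tilde f=\sum f_g\tilde u_g$ extends to a $*$-homomorphism on $A$.

\section{Almost invariant multipliers}\label{Sec:SR}
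\begin{defi}
The group $\Gamma$ has the \emph{Schur--Reiter property} if for every finite $S\subseteq\Gamma$ and $\varepsilon>0$ there is a finitely supported $m:\Gamma\rightarrow\CC$ with $m(e)=1$ and $\cb{m_s-m}\leq\varepsilon$ for all $s\in S$. It has the \emph{bounded} Schur--Reiter property if in addition $\cb m$ can be bounded independently of $S$ and $\varepsilon$.
\end{defi}

The property will be used in the following form.

\begin{lemma}\label{Lem:R}
Suppose that $\Gamma$ has the Schur--Reiter property. For every finite $S\subseteq\Gamma$ and $\varepsilon>0$ there are a finitely supported $m:\Gamma\rightarrow\RR$ with $m(e)=1$ and a positive invertible operator $R$ on $V$ such that
$$\norm{R\delta_x}\leq1\quad\text{and}\quad\norm{R^{-1}(m_{xs}-m_x)}\leq\varepsilon\qquad(x\in\Gamma,\ s\in S).$$
\end{lemma}
\begin{proof}
Passing to real parts we may take $m$ real. If the numbers $\cb{m_s-m}$ are small enough, a direct sum of factorizations gives
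$$(m_{xs}-m_x)(y)=\lk\xi_s(x),\eta(y)\rk,\qquad\norm{\xi_s(x)}\leq\varepsilon/2,\quad\norm{\eta(y)}\leq1/2.$$
Put $K=4\norm m_2/\varepsilon$. For finitely supported $v$ define
$$|v|_0^2=\Big\lVert\sum_yv(y)\eta(y)\Big\rVert^2+\tfrac14\norm v_2^2,\qquad |v|^2=\inf_{v=v'+v''}\big(|v'|_0^2+K^2\norm{v''}_2^2\big),$$
where $v',v''$ are finitely supported. Then $|\cdot|$ is a Hilbert norm equivalent to $\norm\cdot_2$, so $|v|=\norm{Rv}$ for a positive invertible $R$. We have $|\delta_x|\leq|\delta_x|_0\leq1$. Moreover
$$|\lk m_{xs}-m_x,v'+v''\rk|\leq\tfrac\varepsilon2|v'|_0+\tfrac\varepsilon2K\norm{v''}_2,$$
so $|\lk m_{xs}-m_x,v\rk|\leq\varepsilon\norm{Rv}$. This is the second inequality.
\end{proof}

By a \emph{compact convex $\Gamma$-space} we mean a non-empty compact metrizable convex subset of a locally convex space on which $\Gamma$ acts by affine homeomorphisms.

\begin{kor}\label{Cor:Z}
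If $\Gamma$ has the Schur--Reiter property, then there is a compact convex $\Gamma$-space $Z$ such that the groupoid $Z\rtimes\Gamma$ carries a continuous proper function of negative type.
\end{kor}
\begin{proof}
Let $S_i$ be an increasing sequence of finite sets with union $\Gamma$. Choose $m^i$ and $R_i$ for $(S_i,2^{-i})$ as in Lemma \ref{Lem:R} and put
$$k_0(x,y)=\sum_i\norm{R_i^{-1}(m^i_x-m^i_y)}^2.$$
This kernel is of negative type, and it is bounded above by a function of $x^{-1}y$. Pairing with $R_i\delta_y$ shows that the $i$-th term is at least $1$ if $x^{-1}y\notin\supp m^i$. So $k_0$ is also bounded below by a proper function of $x^{-1}y$. Let $Z\subseteq\RR^{\Gamma\times\Gamma}$ be the closed convex hull of the left translates of $k_0$. Its points are kernels of negative type satisfying the same bounds. Hence $Z$ is compact, and $(k,g)\mapsto k(e,g)$ is as required.
\end{proof}

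The group $\Gamma$ is \emph{$M_3$-weakly amenable} \cite{Pis,Ver} if there are finitely supported functions $\varphi_i\rightarrow1$ pointwise and a constant $C$ such that
$$\varphi_i(ghk)=\lk\xi_i(g),\pi_i(h)\eta_i(k)\rk\qquad(g,h,k\in\Gamma),$$
where $\xi_i,\eta_i$ are Hilbert space valued maps, $\pi_i$ is an operator valued map, and all three are bounded by $C$. The analogous condition with two variables is weak amenability.

\begin{prop}\label{Prop:M3}
Every $M_3$-weakly amenable group has the bounded Schur--Reiter property.
\end{prop}
\begin{proof}
Let $\mathcal M$ be an ultrapower, along a free ultrafilter, of the Banach space of functions with $\cb\varphi<\infty$. Then $\Gamma$ acts isometrically on $\mathcal M$ by left translation. For finitely many real numbers $t_g$ we have
$$\Big\lVert\sum t_g\varphi_i(g\,\cdot\,)\Big\rVert_{\mathrm{cb}}\leq C^2\Big\lVert\sum t_g\xi_i(g)\Big\rVert.$$
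An ultraproduct of Hilbert spaces is a Hilbert space. So the orbit of $(\varphi_i)\in\mathcal M$ is the image of a bounded subset of a Hilbert space under a bounded real-linear map, and its closed convex hull is weakly compact. By the Ryll-Nardzewski theorem this hull contains a fixed point. Choose a finite convex combination of translates of $(\varphi_i)$ within distance $\varepsilon$ of the fixed point, and let $m^i$ be its coordinates. Then $m^i$ is finitely supported, $\cb{m^i}\leq C^3$ and $m^i(e)\rightarrow1$. For each $s$ the limit of $\cb{m^i_s-m^i}$ along the ultrafilter is at most $2\varepsilon$. It remains to divide a suitable $m^i$ by $m^i(e)$.
\end{proof}

We call $\Gamma$ a \emph{measure subgroup} of a countable group $\Lambda$ if the two groups have commuting measure preserving actions on a standard measure space such that both actions have a measurable fundamental domain, and that of $\Lambda$ has finite positive measure. Subgroups of $\Lambda$ and groups measure equivalent to $\Lambda$ are examples. The following proof uses the induction of multipliers from \cite{CH,Jol}.

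\begin{prop}\label{Prop:ME}
The bounded Schur--Reiter property passes to finite direct products and to measure subgroups.
\end{prop}
\begin{proof}
For products use tensor products of multipliers. Let $\Gamma$ be a measure subgroup of $\Lambda$. Write the coupling as $\Lambda\times\Omega$ for a probability space $\Omega$, so that $g(\lambda,\omega)=(c(g,\omega)\lambda,g\omega)$ for a cocycle $c$. For a finitely supported $m$ on $\Lambda$ with $m(e)=1$ and $\cb m\leq C$, put $\hat m(g)=\int m(c(g,\omega))\,d\omega$. This is a coefficient of $L^2(\Lambda\times\Omega)$, which is a multiple of the regular representation of $\Gamma$. Thus $\hat m\in A(\Gamma)$, so $\hat m$ is a $\cb\cdot$-limit of finitely supported functions. Also $\hat m(e)=1$.

With $\phi_\omega(x)=c(x^{-1},\omega)^{-1}$ we have
$$\hat m(x^{-1}y)=\int m\big(\phi_\omega(x)^{-1}\phi_\omega(y)\big)\,d\omega,$$
so $\cb{\hat m}\leq C$. The distribution of $\phi_\omega(x)^{-1}\phi_\omega(xs)=c(s^{-1},x^{-1}\omega)^{-1}$ does not depend on $x$. Given $S$ and $\delta>0$, choose a finite $S'\subseteq\Lambda$ which contains this element with probability at least $1-\delta$ for each $s\in S$. Lemma \ref{Lem:Schur}(2) gives
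$$\cb{\hat m_s-\hat m}\leq\sum_{s'\in S'}\cb{m_{s'}-m}+2C\sqrt\delta\qquad(s\in S).$$
The right side can be made arbitrarily small by choosing first $\delta$ and then $m$.
\end{proof}

\section{The Baum--Connes conjecture}\label{Sec:Main}
This section is devoted to the following result.

\begin{satz}\label{Thm:BC}
A countable group with the Schur--Reiter property satisfies the Baum--Connes conjecture with coefficients.
\end{satz}

We shall use three known facts, all for separable coefficient algebras.
\begin{enumerate}
\item[(F1)] A second countable locally compact Hausdorff \'etale groupoid with a continuous proper function of negative type satisfies the Baum--Connes conjecture with coefficients \cite{Tu}.
\item[(F2)] Let $Z$ be a second countable locally compact $\Gamma$-space and $D$ a $Z\rtimes\Gamma$-algebra. Then the assembly maps of $Z\rtimes\Gamma$ and of $\Gamma$ with coefficients in $D$ are canonically isomorphic \cite{CEO03}.
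\item[(F3)] (Going-Down principle.) An equivariant $*$-homomorphism $B\rightarrow B'$ which induces isomorphisms $\K_*(B\rtimes H)\cong\K_*(B'\rtimes H)$ for all finite subgroups $H\subseteq\Gamma$ induces an isomorphism on $\K_*^{\mathrm{top}}(\Gamma;\cdot)$ \cite{CEO04}.
\end{enumerate}
They will reduce Theorem \ref{Thm:BC} to the next statement.

\begin{satz}\label{Thm:Inj}
Let $\Gamma$ have the Schur--Reiter property and let $Z$ be a compact convex $\Gamma$-space. Then for every $\Gamma$-algebra $B$ the natural map
$$\K_*(B\rtimes_r\Gamma)\rightarrow\K_*\big((B\otimes C(Z))\rtimes_r\Gamma\big)$$
is injective.
\end{satz}

We prepare the proof with four lemmas. Let $B$ be unital and $A=B\rtimes_r\Gamma$. Put
$$\mathcal A=\bigoplus_k\mathcal B(F_k)\otimes A,\qquad\mathcal I=\bigoplus_k\mathcal K(F_k)\otimes A.$$
Suppose that $\partial$ is a bounded differential of degree $-1$ on $F$, and that
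$$\partial H+H\partial=1-\Pi,\qquad\Pi\partial=0$$
for a bounded operator $H$ of degree $1$ and a rank one orthogonal projection $\Pi$ on $F_0$. An element $X\in\mathcal A$ is a \emph{chain map} if $[\partial,X]=0$. It then acts on homology by an element $\chi(X)\in A$, given by $\Pi X\Pi=\Pi\otimes\chi(X)$, and $\chi$ is a homomorphism. For arbitrary $X\in\mathcal A$ the commutator $[\partial,X]$ anticommutes with $\partial$, so $[\partial,H[\partial,X]]=(1-\Pi)[\partial,X]$. Therefore
\begin{equation}\label{Eq:Natural}
X^\natural=\Pi+(1-\Pi)X-H[\partial,X]
\end{equation}
is a chain map, and $\chi(X^\natural)=1$.

\begin{lemma}\label{Lem:Index}
Suppose in addition that $\partial H'+H'\partial=1-P$, where $P$ has finite rank and $H'$ is an operator of degree $1$ with $\norm{H'}\leq1/L$. Let $(X_s)_{s\in[0,1]}$ be a continuous path of invertible elements of $\mathcal A$ with
$$\norm{[\partial,X_s]}\,\norm{X_s^{-1}}<L\quad\text{for all }s.$$
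If $X_0$ and $X_1$ are chain maps, then $[\chi(X_0)]=[\chi(X_1)]$ in $\K_1(A)$.
\end{lemma}
\begin{proof}
Let $\mathcal D\subseteq\mathcal A$ be the Banach algebra of those $X$ with $[\partial,X]\in\mathcal K(F)\otimes A$. Let $\mathcal D_0$ be the subalgebra of chain maps, and put $\mathcal I_0=\mathcal I\cap\mathcal D_0$. The elements $X_s-H'[\partial,X_s]$ are invertible, and their commutators with $\partial$ equal $P[\partial,X_s]$. They form a path of invertibles in $\mathcal D$ from $X_0$ to $X_1$. So the class $\zeta=[X_0]-[X_1]\in\K_1(\mathcal D_0)$ vanishes in $\K_1(\mathcal D)$.

For $X\in\mathcal D$ we have $X-X^\natural\in\mathcal I$, so $\mathcal D_0/\mathcal I_0=\mathcal D/\mathcal I$. Comparing the two six-term sequences, we find that $\zeta$ is the image of a class $\zeta'\in\K_1(\mathcal I_0)$ which vanishes in $\K_1(\mathcal I)$.

A chain map is triangular with respect to the closed subspace $\partial F_{k+1}\subseteq F_k$. For $k\geq1$ the differential identifies the quotient with $\partial F_k$, and for $k=0$ the quotient is the homology. Scaling the off-diagonal entry to zero is a homotopy of homomorphisms. Let $b_k\in\K_1(A)$ be the image of $\zeta'$ under restriction to $\partial F_{k+1}$. Then the image of $\zeta'$ in $\K_1(\mathcal K(F_k)\otimes A)=\K_1(A)$ is $b_k+b_{k-1}$ for $k\geq1$ and $b_0+\chi_*(\zeta')$ for $k=0$. All these images vanish and $b_N=0$. Hence $\chi_*(\zeta)=\chi_*(\zeta')=0$.
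\end{proof}

We now introduce the differentials to which this is applied. Fix a finitely supported $m:\Gamma\rightarrow\RR$ with $m(e)=1$. An \emph{$L$-weight} is a function $\alpha:\Gamma\rightarrow[1,L]$ that equals $1$ on $\supp m$ and equals $L$ outside a finite set. Put
$$\partial_0=\sum_ya_y^*c_y,\qquad\partial_1=\partial_0-a_\infty^*c(m),\qquad\partial_\alpha=\sum_y\alpha(y)a_y^*c_y-a_\infty^*c(m).$$
Let $p\in W$ be the unit vector in the direction of $m+\delta_\infty$. Let $n_p=a^*(p)a(p)$ and $\Delta=N-n_p$. The operator $\Delta$ is bosonic and has spectrum in $\{0,1,\dots,N\}$. Its kernel on $F$ is spanned by $p^{\otimes N}\in F_0$. From now on $\Pi$ is the projection onto this kernel, and $\Delta^{-1}$ is the inverse of $\Delta$ on the range of $1-\Pi$, extended by zero.

\begin{lemma}\label{Lem:Contract}
Let $\alpha$ be an $L$-weight.
\begin{enumerate}
\item We have $\Pi\partial_\alpha=0$ and $\partial_\alpha H+H\partial_\alpha=1-\Pi$ for an operator $H=h\Delta^{-1}$, where $\rn h\leq\sqrt N\norm R$ for every positive invertible $R$.
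\item The differential $\partial_\alpha$ satisfies the additional hypothesis of Lemma \ref{Lem:Index}.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\partial_\alpha=\partial(J)$ with $Jv=\alpha v-\lk m,v\rk\delta_\infty$. The range of $J$ is $p^\perp$, and $J^*J\geq1$. So $J'=J(J^*J)^{-1}$ is a contraction, $J'^*J=1$, and $JJ'^*$ is the projection onto $p^\perp$. For $h=\partial(J')^*$, formula \eqref{Eq:Laplace} gives $\partial_\alpha h+h\partial_\alpha=\Delta$. In particular $\Delta$ commutes with $\partial_\alpha$, and the identities in (1) follow. By \eqref{Eq:Conj}, conjugating $h$ with $\ext(R)U_x$ produces $\partial(J''R)^*$ for a contraction $J''$. This gives the norm bound.

For (2), choose a finite set $E\supseteq\supp m$ outside which $\alpha=L$. Both $JJ^*$ and $J^*J$ act on $\ell^2(\Gamma\setminus E)$ as the scalar $L^2$. By \eqref{Eq:Laplace} the operator $D=\partial_\alpha\partial_\alpha^*+\partial_\alpha^*\partial_\alpha$ dominates $L^2$ times the number of particles in $\Gamma\setminus E$. The states without such particles span a finite-dimensional space. So the spectral projection $P$ of $D$ for $[0,L^2)$ has finite rank, and we can take $H'=\partial_\alpha^*D^{-1}(1-P)$.
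\end{proof}

The next lemma says that states with few bosons on $\supp m$ are far from the homology. Let $Q_t$ be the bosonic projection onto the states with $\sum_{y\in\supp m}n_y\leq t$.

\begin{lemma}\label{Lem:Far}
Let $0<\theta\leq1/300$. Then $\norm{\Delta^{-1}Q_{2\theta N}}\leq4/N$ for all large $N$, and $\norm{\Pi Q_{2\theta N}}\rightarrow0$ as $N\rightarrow\infty$.
\end{lemma}
\begin{proof}
Since $\norm m_2\geq1$, the coefficient of $\delta_\infty$ in $p$ is at most $1/\sqrt2$. So $\norm{a(p)Q_t}\leq\sqrt{N/2}+\sqrt t$, and for $t=3\theta N$ we get $\norm{Q_tn_pQ_t}\leq\frac23N$. The operator $n_p$ raises the number of bosons on $\supp m$ by at most one. With $j=\lfloor\theta N\rfloor$ it follows that
$$\norm{(n_p/N)^iQ_{2\theta N}}\leq(2/3)^i\qquad(0\leq i\leq j).$$
Now use $\Pi=\Pi(n_p/N)^j$, the bound $\norm{\Delta^{-1}}\leq1$, and
\[N\Delta^{-1}=(1-\Pi)\sum_{i<j}(n_p/N)^i+N\Delta^{-1}(n_p/N)^j.\qedhere\]
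\end{proof}

A \emph{flat sequence} is a sequence of finitely supported functions $w^j:\Gamma\rightarrow[0,1]$ with $\norm{w^j_g-w^j}_\infty\rightarrow0$ for every $g\in\Gamma$. Given a finite set $E$, there is a flat sequence whose terms equal $1$ on $E$. Indeed, take an increasing sequence of finite symmetric sets $S_j\ni e$ with union $\Gamma$, and let $w^j$ be the average of the indicator functions of $S_jE,S_j^2E,\dots,S_j^jE$.

Let $Y$ be the set of finitely supported functions $\nu:\Gamma\rightarrow[0,1]$ with $\norm\nu_1\leq1$. Let $C_u(Y)$ be the $\Gamma$-algebra of bounded functions on $Y$ that are uniformly continuous for $\norm\cdot_1$. If $\varphi\in C_u(Y)\otimes B$ and $w:\Gamma\rightarrow[0,1]$ is finitely supported, we write $\varphi[w]$ for the diagonal $B$-valued bosonic operator that multiplies a basis vector with occupation numbers $n$ by $\varphi(wn/N)$.

\begin{lemma}\label{Lem:Flat}
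Let $\varphi=\sum\varphi_gu_g\in(C_u(Y)\otimes B)\rtimes_r\Gamma$ be an invertible finite sum with $\norm{\varphi^{-1}}\leq C$. Fix $N$ and a flat sequence $(w^j)$. If $j$ is large, then for all $s\in[0,1]$ the element $\sum_g\varphi_g[sw^j]\tilde u_g\in\mathcal A$ is invertible, and its inverse has norm at most $2C$.
\end{lemma}
\begin{proof}
Fix a degree $k$ and put $q=N-k$ and $I=(\Gamma\sqcup\{\infty\})^q$. The operator in question is the restriction to symmetric tensors of a permutation invariant operator on $\mathcal H=\ell^2(I)\otimes\ext^kV\otimes\ell^2(\Gamma,H_B)$, defined by the same formula. It suffices to treat the latter. The map
$$[0,1]^q\times I\rightarrow Y,\qquad(\vartheta,x)\mapsto\frac1N\sum_{x_i\neq\infty}\vartheta_i\delta_{x_i},$$
is equivariant and uniformly Lipschitz in $\vartheta$. So $\varphi$ pulls back to an element of
$$C([0,1]^q)\otimes\big((\ell^\infty(I)\otimes B)\rtimes_r\Gamma\big)$$
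whose inverse has norm at most $C$. The second factor acts on $\mathcal H$ with $u_g\mapsto\tilde u_g$, because conjugation by $\mathbf W_1$ turns this covariant pair into a regular one. For each $j$ and $s$, let the first factor act by the substitution $\vartheta_i=sw^j(x_i)$, where $w^j(\infty)=0$. By flatness the two actions commute asymptotically as $j\rightarrow\infty$, uniformly in $s$. As the first factor is nuclear, they define a unital $*$-homomorphism from the tensor product to $\prod_jD/\bigoplus_jD$, where $D=C([0,1],\mathcal B(\mathcal H))$. It sends the pull-back of $\varphi$ to the class of our sequence of operators, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Inj}]
The group $\K_*(B\rtimes_r\Gamma)$ is a natural direct summand of $\K_*(B^+\rtimes_r\Gamma)$, and $\K_0(A)$ is a natural direct summand of $\K_1(C(\mathbb T)\otimes A)$. So we may assume that $B$ is unital and consider only $\K_1$.

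Take a class in the kernel. Replacing $B$ by a matrix algebra over $B$, we can represent it by an invertible finite sum $f=\sum f_gu_g$ that is joined to $1$ by a path of invertibles in $(B\otimes C(Z))\rtimes_r\Gamma$. By approximation we may take the path to be piecewise linear and of the form
$$f_t=\sum_{g\in S}f_{t,g}u_g,\qquad f_0=f,\quad f_1=1,$$
where $S\ni e$ is finite and each $f_{t,g}$ is a $B$-valued polynomial in continuous affine functions on $Z$. Put
$$C=\max_t\norm{f_t^{-1}},\qquad M=\sum_g\max_t\norm{f_{t,g}},\qquad\varepsilon=\frac1{4CM}.$$
We will show that $[f]=0$ in $\K_1(A)$. The data $(m,R)$, $\theta$, $N$, $w$, $L$ and $\alpha$ will be chosen in this order. Choose $m$ and $R$ for $(S,\varepsilon)$ by Lemma \ref{Lem:R}. Then choose $0<\theta\leq1/300$ with
\begin{equation}\label{Eq:Theta}
4\norm RM\sqrt\theta\leq\frac1{16C}.
\end{equation}

\emph{Step 1: Barycentres.} Fix $z_0\in Z$. For $0\neq\nu\in Y$ let $\beta(\nu)=\norm\nu_1^{-1}\sum_x\nu(x)\,xz_0\in Z$. Let $\tau:[0,1]\rightarrow[0,1]$ be piecewise linear, equal to $0$ on $[0,\theta/2]$ and equal to $1$ on $[\theta,1]$. Define
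$$\varphi_g(\nu)=f_{\tau(\norm\nu_1),g}(\beta(\nu)),\qquad\varphi_g(0)=f_g.$$
The functions $\varphi_g$ are Lipschitz on $Y$, say with constant $\ell$. For $\norm\nu_1\geq\theta$ we have $\varphi_e(\nu)=1$ and $\varphi_g(\nu)=0$ for $g\neq e$.

The path $(f_t)$ lies in the reduced crossed product of the algebra of those functions in $C([0,1]\times Z,B)$ that are constant on $\{0\}\times Z$. It is invertible there by spectral permanence. The element $\varphi=\sum\varphi_gu_g$ is its image under the map induced by a unital equivariant $*$-homomorphism to $C_u(Y)\otimes B$. So $\varphi$ satisfies the hypothesis of Lemma \ref{Lem:Flat}.

Put $K=2|S|\,\norm{R^{-1}}\,\ell+1$. By Lemma \ref{Lem:Far} we can fix $N\geq1/\theta$ such that
\begin{equation}\label{Eq:N}
\norm{\Delta^{-1}Q_{2\theta N}}\leq\frac4N,\qquad3M\norm{\Pi Q_{2\theta N}}+\frac{4\norm RK}{\sqrt N}\leq\frac1{16C}.
\end{equation}
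By Lemma \ref{Lem:Flat} we can then fix a finitely supported $w:\Gamma\rightarrow[0,1]$, equal to $1$ on $\supp m$, such that the elements
$$X'_s=\sum_g\varphi_g[sw]\tilde u_g\qquad(0\leq s\leq1)$$
have inverses of norm at most $2C$. Note that $X'_0=\tilde f$. We write $\Phi_g=\varphi_g[w]$.

\emph{Step 2: Correcting the action on fermions.} For $g\in S$ put
$$T_g=1+c_e^*\,c(m_g-m),\qquad X=\sum_g\Phi_gT_g\tilde u_g.$$
By \eqref{Eq:Conj} and Lemma \ref{Lem:R} we have $\rn{c_e^*}\leq1$ and $\rn{c(m_g-m)}\leq\varepsilon$. Hence $\rn{X-X'_1}\leq M\varepsilon=1/(4C)$. On the other hand $\rn{(X_1')^{-1}}\leq2C$ by \eqref{Eq:SameNorm}. So the segment from $X_1'$ to $X$ consists of invertible elements, and
\begin{equation}\label{Eq:Inverse}
\rn{X^{-1}}\leq4C,\qquad\rn{X-1}\leq3M.
\end{equation}

Since $m(e)=1$, the anticommutation relations give
$$c(m)T_g=T_gc(m_g),\qquad[\partial_0,T_g]=a_e^*c(m_g-m).$$
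Moreover $U_g$ commutes with $\partial_0$ and $a_\infty^*$, we have $U_gc(m)=c(m_g)U_g$, and $\Phi_g$ commutes with $a_\infty^*c(m)$. Therefore
$$[\partial_1,X]=\sum_g[\partial_0,\Phi_g]T_g\tilde u_g+\sum_{g\neq e}\Phi_ga_e^*\,c(m_g-m)\tilde u_g.$$
For $g\neq e$ the operator $\Phi_g$ vanishes on states with $n_e\geq\theta N$. So the second sum has $\rn\cdot$-norm at most $M\sqrt{\theta N}$.

For the first sum, every translate of $[\partial_0,\Phi_g]$ has the form $\sum_ya_y^*D_yc_y$ with $B$-valued bosonic operators $D_y$ of norm at most $\ell/N$. This is the composition of
$$\kappa:\ext^kV\rightarrow\ext^{k-1}V\otimes V,\qquad\kappa(\xi)=\sum_yc_y\xi\otimes\delta_y,$$
which has norm $\sqrt k\leq\sqrt N$, with the row $(a_y^*D_y)_y$, which has norm at most $\sqrt N\,\ell/N$. Conjugation by $\ext(R)$ leaves the row unchanged and replaces $\kappa$ by $(1\otimes R^{-1})\kappa$. So $\rn{[\partial_0,\Phi_g]}\leq\norm{R^{-1}}\ell$. As $\rn{T_g}\leq2$, we conclude that
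\begin{equation}\label{Eq:Comm}
\rn{[\partial_1,X]}\leq K-1+M\sqrt{\theta N}.
\end{equation}

\emph{Step 3: A path of invertibles.} For $s\in[0,1]$ define $t_s:W\rightarrow W$ by $t_sv=v-s\lk m,v\rk\delta_\infty$, and put
$$X''_s=\Sym(t_s)\tilde f\Sym(t_s)^{-1}.$$
Follow $(X''_s)$ backwards from $X''_1$ to $\tilde f$, then $(X'_s)$ from $\tilde f$ to $X'_1$, and then the segment from $X'_1$ to $X$. This is a compact path $\mathcal P$ of invertible elements. Its points have the form $\sum_{g\in S}Y_g\tilde u_g$, where the coefficients $Y_g\in\mathcal B(F)\otimes B$ are uniformly bounded and commute with $a_y^*c_y$ for all $y$ outside the finite set $E=\supp w\cup S\cdot\supp m$.

Let $L>1$. Take a flat sequence $(w^j)$ equal to $1$ on $E$ and consider the $L$-weights $\alpha=L-(L-1)w^j$. The operator $\partial_\alpha-\partial_1=\sum_y(\alpha(y)-1)a_y^*c_y$ commutes with all the $Y_g$. Its commutator with $U_g$ has norm at most $\sqrt N\norm{\alpha_g-\alpha}_\infty$, which tends to zero with $j$. Likewise $\ext(\alpha)^{-1}U_g\ext(\alpha)\rightarrow U_g$ in norm. Put $X^\flat=\ext(\alpha)^{-1}X''_1\ext(\alpha)$. Whatever $L$ is, for large $j$ we thus have
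\begin{equation}\label{Eq:Alpha}
\begin{gathered}
\norm{[\partial_\alpha-\partial_1,X']}\leq1\ \text{ for all }X'\in\mathcal P,\qquad\rn{[\partial_\alpha-\partial_1,X]}\leq1,\\
\norm{X^\flat-X''_1}\leq\tfrac12\norm{(X''_1)^{-1}}^{-1}.
\end{gathered}
\end{equation}

\emph{Step 4: The two ends.} Suppose that $\alpha$ satisfies \eqref{Eq:Alpha}. The element $\tilde f$ is a chain map for $\partial_0$. By \eqref{Eq:Laplace} the homology of $\partial_0$ is spanned by the invariant vector $\delta_\infty^{\otimes N}$, so $\tilde f$ acts on it by $f$. The invertible operator $\Sym(t_1)\otimes\ext(\alpha)^{-1}$ conjugates $\partial_0$ to $\partial_\alpha$ and $\tilde f$ to $X^\flat$. Hence $X^\flat$ is a chain map for $\partial_\alpha$ with $\chi(X^\flat)=f$.

At the other end, form $X^\natural$ as in \eqref{Eq:Natural}, using $\partial_\alpha$ and the operator $H=h\Delta^{-1}$ of Lemma \ref{Lem:Contract}. Since $T_e=1$ and $w=1$ on $\supp m$, we have $X-1=Q_{\theta N}(X-1)$. The operator $\partial_\alpha$ creates only one boson, so $[\partial_\alpha,X]=Q_{2\theta N}[\partial_\alpha,X]$. Thus
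$$X-X^\natural=\Pi Q_{2\theta N}(X-1)+h\,\Delta^{-1}Q_{2\theta N}[\partial_\alpha,X].$$
The operators $\Pi Q_{2\theta N}$ and $\Delta^{-1}Q_{2\theta N}$ are bosonic, so \eqref{Eq:SameNorm} applies to them. From Lemma \ref{Lem:Contract} and \eqref{Eq:Theta}--\eqref{Eq:Alpha} we obtain
$$\rn{X-X^\natural}\leq3M\norm{\Pi Q_{2\theta N}}+\sqrt N\norm R\cdot\frac4N\big(K+M\sqrt{\theta N}\big)\leq\frac1{8C}.$$
By \eqref{Eq:Inverse}, every point of the segment from $X$ to $X^\natural$ is invertible, with inverse of $\rn\cdot$-norm at most $8C$.

\emph{Step 5: Conclusion.} Attach to $\mathcal P$ the segments from $X^\flat$ to $X''_1$ and from $X$ to $X^\natural$. We get a path of invertibles between two chain maps for $\partial_\alpha$. On the attached segments the commutators with $\partial_\alpha$ are multiples, by scalars in $[0,1]$, of those at the endpoints of $\mathcal P$. So along the whole path these commutators have norm at most $1+\max_{X'\in\mathcal P}\norm{[\partial_1,X']}$. By \eqref{Eq:Alpha} and Step 4 the norms of the inverses are bounded in terms of $\mathcal P$, $C$, $R$ and $N$.

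Neither bound depends on $L$ or $\alpha$. We now choose $L$ larger than their product, and then $\alpha$ satisfying \eqref{Eq:Alpha}. Lemmas \ref{Lem:Index} and \ref{Lem:Contract} give
\[[f]=[\chi(X^\flat)]=[\chi(X^\natural)]=[1]=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:BC}]
Let $Z$ be as in Corollary \ref{Cor:Z} and let $B$ be a separable $\Gamma$-algebra. Consider the commutative diagram
$$\begin{array}{ccc}
\K_*^{\mathrm{top}}(\Gamma;B)&\xrightarrow{\ \mu_B\ }&\K_*(B\rtimes_r\Gamma)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\K_*^{\mathrm{top}}(\Gamma;B\otimes C(Z))&\longrightarrow&\K_*\big((B\otimes C(Z))\rtimes_r\Gamma\big).
\end{array}$$
A finite subgroup of $\Gamma$ fixes a point of $Z$, and $Z$ contracts linearly and equivariantly to that point. So the left arrow is bijective by (F3). The lower arrow is bijective by (F1) and (F2). Hence the right arrow is surjective. It is injective by Theorem \ref{Thm:Inj}, and therefore $\mu_B$ is bijective.
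\end{proof}

\section{Relatively hyperbolic groups}\label{Sec:RelHyp}
In this section $\Gamma$ is generated by a finite symmetric set $S$ and is hyperbolic relative to a finite, possibly empty, family of amenable subgroups $P_i$. We prove:

\begin{satz}\label{Thm:RelHyp}
The group $\Gamma$ has the bounded Schur--Reiter property.
\end{satz}

In particular $\Gamma$ is weakly amenable. This was shown for hyperbolic groups by Ozawa \cite{Oza}, whose factorization we adapt, and for peripheral subgroups of polynomial growth by Guentner, Reckwerdt and Tessera \cite{GRT}. To obtain almost invariance we perturb the metric at random so that geodesics coalesce, a phenomenon studied in \cite{BM}.

Let $\mathcal X$ be the coned-off Cayley graph. It is obtained from the Cayley graph by adding a \emph{cone vertex} for each coset $xP_i$ and joining it to every element of that coset. Let $d$ be the graph metric. We use that $\mathcal X$ is hyperbolic and \emph{fine}, which means that each edge lies on only finitely many circuits (embedded loops) of any given length \cite{Bow,Hru}. There are finitely many orbits of edges. So this finiteness is uniform, and there are finitely many orbits of circuits of each length.

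Call an edge path $(\gamma_0,\dots,\gamma_l)$ \emph{tame} if $d(\gamma_i,\gamma_j)\geq|i-j|/6$ for all $i,j$. By the Morse lemma there is an integer $C_0$ such that two tame paths whose corresponding endpoints are at distance at most $1$ have Hausdorff distance at most $C_0$. For $x\in\Gamma$ fix a geodesic $\sigma_x$ from $x$ to $e$, and let $T(x)$ be the union of all tame paths from $x$ to $e$. We regard oriented paths as integral $1$-chains. The following lemma is a standard consequence of fineness.

\begin{lemma}\label{Lem:Tube}
There is a constant $D$ such that the following holds for every $x\in\Gamma$.
\begin{enumerate}
\item For each $\rho$, the number of edges of $T(x)$ meeting a ball of radius $\rho$ is bounded independently of $x$ and of the ball.
\item Let $\gamma$ be a tame path from $x$ to $e$ and $v$ a vertex. On the edges at $v$, the chain $\gamma-\sigma_x$ agrees with a sum of oriented circuits of length at most $D$, each of which contains an edge of $T(x)$ at $v$.
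\end{enumerate}
\end{lemma}
\begin{proof}
In (2) we may assume that $v$ lies on $\gamma$ or $\sigma_x$. Let $\gamma_i$ be a vertex of $\gamma$ nearest to $v$, and let $n$ be large compared with the Morse constants. Let $\gamma'$ be the part of $\gamma$ with indices within $n$ of $i$. Join the two ends of $\gamma'$ to nearest points of $\sigma_x$ by geodesics. These connectors have length at most $C_0$, and are trivial at $x$ and $e$. They cut $\gamma-\sigma_x$ into three closed walks. By the Morse lemma and tameness, each outer walk is trivial or far from $v$. The middle walk has length at most a constant $D$, and as a chain it is a sum of circuits built from its own edges. Discarding the circuits that miss $v$ proves (2).

Now let $\{\gamma_i,\gamma_{i+1}\}$ be an edge not on $\sigma_x$, and take $v=\gamma_i$. This edge occurs exactly once in the middle walk, so it lies on one of the circuits. Its removal splits $\gamma'$ into two disjoint arcs. These stay disjoint when the connectors are attached, since $n$ is large. Hence the circuit contains an edge of $\sigma_x$. So every edge of $T(x)$ lies on $\sigma_x$ or shares a circuit of length at most $D$ with an edge of $\sigma_x$. Part (1) follows from uniform fineness.
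\end{proof}

Let $\omega$ assign a length $1$ or $2$ to each edge, and let $d_\omega$ be the resulting metric. Then $d\leq d_\omega\leq2d$, and $d_\omega$-geodesics are tame. Let $\gamma$ be a $d_\omega$-geodesic between $x,y\in\Gamma$. Let $u$ be a vertex of $\gamma$ that is $d_\omega$-nearest to $e$, and let $\tau$ be a $d_\omega$-geodesic from $u$ to $e$. For vertices $p\in\gamma$ and $q\in\tau$ we have $d_\omega(u,q)\leq d_\omega(p,q)$, and so $d_\omega(p,u)+d_\omega(u,q)\leq3d_\omega(p,q)\leq6d(p,q)$. Thus
\begin{equation}\label{Eq:Hub}
\text{the concatenations }\gamma[x,u]\,\tau\text{ and }\gamma[y,u]\,\tau\text{ are tame.}
\end{equation}

We first construct multipliers whose support is bounded in $\mathcal X$. For hyperbolic groups this already proves Theorem \ref{Thm:RelHyp}.

\begin{prop}\label{Prop:Radial}
There is a constant $C$ with the following property. For every $\varepsilon>0$ there are $r\geq1$ and $m:\Gamma\rightarrow\RR$ such that $m(e)=1$, $m(g)=0$ for $d(e,g)>r$, $\cb m\leq C$, and $\cb{m_s-m}\leq\varepsilon$ for all $s\in S$.
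\end{prop}
\begin{proof}
Choose the edge lengths $\omega$ independently and uniformly in $\{1,2\}$. Put
$$H(v)=d_\omega(v,e),\qquad b(x,y)=H(x)+H(y)-d_\omega(x,y).$$
Then $b(x,y)$ is an integer between $0$ and $2\min(H(x),H(y))$. For $j\geq0$ let $k_j(x,y)=\ind[b(x,y)\geq j]$. The constants $C_1,C_2,\dots$ below depend only on $\mathcal X$.

\emph{Claim 1: $\sch{k_j}\leq C_2$ for all $j$ and $\omega$.}
For a vertex $v\in T(x)$ put $\kappa_x(v)=d_\omega(x,v)+H(v)-H(x)$. Since $v$ is within distance $C_0$ of a $d_\omega$-geodesic from $x$ to $e$, we have $0\leq\kappa_x(v)\leq C_1:=4C_0$. For $v\in T(x)\cap T(y)$ the triangle inequality gives
\begin{equation}\label{Eq:Gromov}
2H(v)-\kappa_x(v)-\kappa_y(v)\leq b(x,y),
\end{equation}
with equality for the vertex $u$ of \eqref{Eq:Hub}. Let $T_j(x)$ be the set of vertices $v\in T(x)$ with $j\leq2H(v)\leq j+2C_1+4$. It has bounded diameter, and hence bounded cardinality by Lemma \ref{Lem:Tube}.

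If $b(x,y)\geq j$, then the left side of \eqref{Eq:Gromov} is at least $j$ for some $v\in T_j(x)\cap T_j(y)$. Indeed $\tau\subseteq T(x)\cap T(y)$, and we can take the first vertex $v$ of $\tau$ with $2H(v)\leq j+2C_1+4$. Either $v=u$ or $2H(v)>j+2C_1$. Consequently $k_j(x,y)=1$ if and only if the sets
\begin{gather*}
\{(v,\kappa_x(v)):v\in T_j(x)\},\\
\{(v,a)\in T_j(y)\times\{0,\dots,C_1\}:2H(v)-a-\kappa_y(v)\geq j\}
\end{gather*}
intersect. The claim follows from Lemma \ref{Lem:Schur}(1).

\emph{Claim 2: For $x\in\Gamma$ and $s\in S$ there is a random integer $\rho\geq4$ with $\EE\rho\leq C_3$ such that $k_j(xs,\cdot)=k_j(x,\cdot)$ whenever $0\leq j\leq2H(x)-\rho$.}
Write $\sigma_x=(\sigma_0,\sigma_1,\dots)$ and put $n=8C_0+1$. For $1\leq i\leq d(x,e)-2n$ consider the edges of $T(x)\cup T(xs)$ with both endpoints at $d$-distance between $i$ and $i+2n$ from $x$. Their number is bounded by Lemma \ref{Lem:Tube}. Say that there is a \emph{highway at $i$} if those on $\sigma_x$ have length $1$ and all the others have length $2$. For $i\equiv1$ modulo $2n+1$ these events are independent, and their probabilities are bounded below. Let $i\geq1$ be the first index in this residue class for which there is a highway or $i+2n>d(x,e)$. Put
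$$\rho=4(i+2n)+2C_1+16.$$
Then $\EE\rho$ is bounded. If $i+2n>d(x,e)$, then $\rho>2H(x)$. Since there is nothing to prove when $\rho>2H(x)$, we may assume that $\rho\leq2H(x)$ and that there is a highway at $i$.

We have $|b(xs,y)-b(x,y)|\leq4$. So it suffices to show $b(xs,y)=b(x,y)$ for those $y$ with $b(x,y)\leq2H(x)-\rho+4$. Note that $y=e$ is such a point. Let $\gamma$ be a $d_\omega$-geodesic from $z\in\{x,xs\}$ to $y$, with $u$ as in \eqref{Eq:Hub}. By the equality case of \eqref{Eq:Gromov},
$$d_\omega(z,u)\geq H(z)-H(u)\geq H(z)-\tfrac12b(z,y)-C_1\geq2(i+2n)+2.$$
So $\gamma[z,u]$ lies in $T(z)$ and reaches $d$-distance $i+2n$ from $x$. It therefore has a subpath along which $d(x,\cdot)$ goes from $i$ to $i+n$ and stays between these values. The endpoints of this subpath are within $d$-distance $2C_0$ of $\sigma_i$ and $\sigma_{i+n}$, so its $\omega$-length is at most $n+8C_0<2n$. Hence it uses an edge of the highway. The same holds for a later subpath going from $i+n$ to $i+2n$. The highway is a $d_\omega$-geodesic, so $\gamma$ can be rerouted through $v=\sigma_{i+n}$ without changing its length. This gives $d_\omega(z,y)=d_\omega(z,v)+d_\omega(v,y)$, and likewise $H(z)=d_\omega(z,v)+H(v)$. Thus $b(z,y)=H(v)+H(y)-d_\omega(v,y)$ does not depend on $z$, which proves Claim 2.

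For $t>0$ put $\lambda_0=1$ and $\lambda_j=e^{tj}-e^{t(j-1)}$ for $j\geq1$. Let
$$p_j(x)=\lambda_j^{1/2}e^{-tH(x)}\ind[j\leq2H(x)].$$
Then $\sum_jp_j(x)^2=1$, we have $p_j(x)^2\leq t$ for $j\geq1$, and
$$e^{-td_\omega(x,y)}=\sum_{j\geq0}p_j(x)k_j(x,y)p_j(y).$$
The law of $\omega$ is $\Gamma$-invariant, so $m^t(x^{-1}y)=\EE\,e^{-td_\omega(x,y)}$ defines a function on $\Gamma$. By Lemma \ref{Lem:Schur}(2), $\cb{m^t}\leq C_2$.

Compare the rows $xs$ and $x$. If $j=0$ or $j\leq2H(x)-\rho$, then the rows of $k_j$ agree and $|p_j(xs)-p_j(x)|\leq(e^{2t}-1)p_j(x)$. Over the remaining $j$, the sums of $p_j(x)^2$ and of $p_j(xs)^2$ are each at most $t(\rho+4)$. Lemma \ref{Lem:Schur}(2) now gives
$$\cb{m^t_s-m^t}\leq C_2\Big(e^{2t}-1+2\sqrt{t(C_3+4)}\Big).$$
Fix $t$ so that this is at most $\varepsilon/2$.

It remains to truncate. The kernel $\ind[d_\omega(x,y)=l]$ equals
$$\sum_{a=0}^{2l}\ \sum_{j\geq0}\ind[2H(x)=j+a]\,(k_j-k_{j+1})(x,y)\,\ind[2H(y)=j+2l-a],$$
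so its Schur norm is at most $2C_2(2l+1)$. Therefore
$$m(x^{-1}y)=\EE\big(e^{-td_\omega(x,y)}\ind[d_\omega(x,y)\leq r]\big)$$
converges to $m^t$ in $\cb\cdot$ as $r\rightarrow\infty$. For large $r$ it has the required properties, with $C=C_2+1$.
\end{proof}

Amenability of the $P_i$ allows us to cut the support down to a finite set.

\begin{prop}\label{Prop:Parabolic}
For all $r\geq1$ and $\varepsilon>0$ there are a finitely supported function $\psi$ on $\Gamma$ with $\psi(e)=1$ and unit vectors $\Xi(x)$, $x\in\Gamma$, such that $\norm{\Xi(xs)-\Xi(x)}\leq\varepsilon$ for all $x\in\Gamma$ and $s\in S$, and
$$\big\lVert\psi(x^{-1}y)-\ind[d(x,y)\leq r]\,\lk\Xi(x),\Xi(y)\rk\big\rVert_{\mathrm S}\leq\varepsilon.$$
\end{prop}
\begin{proof}
Let $E_i\subseteq P_i$ be non-empty finite sets. Give the elements of $\Gamma$ independent uniform labels in $[0,1]$, and let $\pi_i(x)$ be the element of $xE_i$ with the least label. Define a homomorphism $J$ from $1$-chains to the free abelian group on the pairs (cone vertex, group element) as follows. It vanishes on Cayley edges and sends the oriented edge from $x$ to $v=xP_i$ to $(v,\pi_i(x))$. Write $J_v$ for its component at $v$.

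For $q\in P_i$ the probability that $\pi_i(x)\neq\pi_i(xq)$ is at most $|E_i\triangle qE_i|/|E_i|$. There are finitely many orbits of circuits of length at most $D$. So for any $\delta>0$ we can choose F\o lner sets $E_i$ such that on each of these circuits $J$ vanishes with probability at least $1-\delta$.

Let $k(x,y)=1$ if $d(x,y)\leq r$ and $J$ vanishes on some geodesic from $x$ to $y$, and let $k(x,y)=0$ otherwise. By invariance, $\psi(x^{-1}y)=\EE\,k(x,y)$ defines a function on $\Gamma$, and $\psi(e)=1$. A geodesic with $J=0$ enters and leaves each cone vertex at points that differ by an element of $E_iE_i^{-1}$. Hence $\psi$ is finitely supported.

For $a\leq r$ let $L_a(x)$ be the set of pairs $(u,J(\gamma))$, where $\gamma$ is a path of length $a$ in $T(x)$ from $x$ to a vertex $u$. Let $L_a'(x)$ be the set of these vertices $u$. By Lemma \ref{Lem:Tube} the sizes of these sets are bounded in terms of $r$. Apply \eqref{Eq:Hub} with all edge lengths equal to $1$. For $l\leq r$ it shows that $d(x,y)\leq l$ if and only if $L'_a(x)\cap L'_b(y)\neq\emptyset$ for some $a,b$ with $a+b\leq l$. It also shows that $k(x,y)=1$ if and only if $L_a(x)\cap L_b(y)\neq\emptyset$ for some $a,b$ with $a+b=d(x,y)\leq r$. So $k$ and $\ind[d\leq r]$ are polynomials, depending only on $r$, in kernels of the kind treated in Lemma \ref{Lem:Schur}(1). Their Schur norms are thus at most a constant $C(r)$, which does not depend on the sets $E_i$ or the labels.

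Let $n>2r$, and choose a residue class modulo $n$ uniformly at random, independently of the labels. Put $h=d(\cdot,e)$, and let $l(x)$ be the largest integer in this class with $l(x)\leq h(x)$. The \emph{tag} of $x$ is the pair
$$\Big(l(x),\ \sum_{h(v)\geq l(x)}J_v(\sigma_x)\Big).$$
Call $x$ \emph{good} if $r\leq h(x)-l(x)<n-r$, and if $J$ vanishes on every circuit of length at most $D$ that contains an edge of $T(x)$ at a vertex $v$ with $h(v)\geq l(x)$. Such vertices lie within distance $n+2C_0$ of $x$. By Lemma \ref{Lem:Tube}(1) and fineness, $x$ fails to be good with probability at most
$$\delta'=2r/n+C'(n)\delta,$$
where $C'(n)$ does not depend on $x$ or the sets $E_i$.

Let $x,y$ be good with $d(x,y)\leq r$, and let $\gamma$ be a geodesic from $x$ to $y$. Then $l(x)=l(y)$, and $h\geq l(x)$ on $\gamma$. By \eqref{Eq:Hub} the chain $\gamma$ is the difference of a tame path from $x$ to $e$ and a tame path from $y$ to $e$. So Lemma \ref{Lem:Tube}(2) gives
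$$J_v(\gamma)=J_v(\sigma_x)-J_v(\sigma_y)\qquad\text{whenever }h(v)\geq l(x).$$
Hence $k(x,y)=1$ if and only if $x$ and $y$ have the same tag.

Let $\Xi(x)$ be the random basis vector indexed by the tag of $x$, viewed as a unit vector in a vector valued $L^2$-space. The random kernel
$$k'=k-\ind[d\leq r]\,\ind[\text{the tags agree}]$$
has Schur norm at most $2C(r)$ and vanishes when both variables are good. Write $k'$ as the sum of its part where $x$ is not good and its part where $x$ is good and $y$ is not. Lemma \ref{Lem:Schur}(2) gives $\sch{\EE k'}\leq4C(r)\sqrt{\delta'}$. Since $k(x,xs)=1$, we also have $\norm{\Xi(xs)-\Xi(x)}^2\leq4\delta'$. To finish, take $n$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:RelHyp}]
By translation invariance of $\cb\cdot$ it suffices to treat the generating set $S$. Given $0<\varepsilon\leq1$, take $m$ and $r$ from Proposition \ref{Prop:Radial}, and then $\psi$ and $\Xi$ from Proposition \ref{Prop:Parabolic}. The function $m'=m\psi$ is finitely supported and $m'(e)=1$. The kernel $m'(x^{-1}y)$ differs from $m(x^{-1}y)\lk\Xi(x),\Xi(y)\rk$ by a kernel of Schur norm at most $C\varepsilon$. Hence $\cb{m'}\leq2C$ and $\cb{m'_s-m'}\leq(1+3C)\varepsilon$ for all $s\in S$.
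\end{proof}

\section{Applications}\label{Sec:Appl}
\subsection{Groups satisfying the conjecture}
Propositions \ref{Prop:M3} and \ref{Prop:ME} and Theorems \ref{Thm:BC} and \ref{Thm:RelHyp} combine to give the following statement, which contains Theorem \ref{ThmB}.

\begin{satz}\label{Thm:Examples}
Let $\Lambda$ be a finite direct product of countable groups, each of which is either $M_3$-weakly amenable, or finitely generated and hyperbolic relative to a finite family of amenable subgroups. Then every measure subgroup of $\Lambda$ has the bounded Schur--Reiter property and satisfies the Baum--Connes conjecture with coefficients.
\end{satz}

\begin{kor}
Every discrete subgroup of a finite product of connected simple Lie groups of real rank one with finite centre satisfies the Baum--Connes conjecture with coefficients.
\end{kor}
\begin{proof}
Each factor has a cocompact lattice, which is a hyperbolic group. Let $\Lambda$ be the product of these lattices. Left and right translation on the ambient Lie group exhibit any discrete subgroup as a measure subgroup of $\Lambda$.
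\end{proof}

\begin{ex}
Let $P$ be an infinite finitely generated simple amenable group \cite{JM}. By \cite{AMO}, the group $P*\ZZ$ and an infinite hyperbolic group with property (T) have a common quotient $\Gamma$ that is hyperbolic relative to a copy of $P$. Then $\Gamma$ has property (T), so \cite{HK} does not apply. It is not hyperbolic, and $P$ has no proper non-trivial normal subgroups along which to perform a Dehn filling. By Theorem \ref{Thm:Examples} it satisfies the Baum--Connes conjecture with coefficients.
\end{ex}

\subsection{Homotopies of twists}
A \emph{homotopy of twists} for a groupoid $G$ is a twist $\Sigma$ over $G\times[0,1]$. It restricts to a twist $\Sigma_t$ over $G$ for each $t$. B\"onicke \cite{Bon} proved that if $G$ is second countable, ample and satisfies the Baum--Connes conjecture with coefficients, then every evaluation map $C_r^*(G\times[0,1];\Sigma)\rightarrow C_r^*(G;\Sigma_t)$ induces an isomorphism in $\K$-theory.

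\begin{kor}
Let $\Gamma$ have the Schur--Reiter property and act on a second countable, totally disconnected, locally compact Hausdorff space $X$. Let $\Sigma$ be a homotopy of twists for $G=X\rtimes\Gamma$. Then evaluation at any $t\in[0,1]$ induces an isomorphism
$$\K_*(C_r^*(G\times[0,1];\Sigma))\cong\K_*(C_r^*(G;\Sigma_t)).$$
In particular $\K_*(C_r^*(\Gamma,e^{ic}))\cong\K_*(C_r^*(\Gamma))$ for every real $2$-cocycle $c$ on $\Gamma$.
\end{kor}
\begin{proof}
By Theorem \ref{Thm:BC} and (F2), the groupoid $G$ satisfies the Baum--Connes conjecture with coefficients. So B\"onicke's theorem applies. For the last statement let $X$ be a point and use the homotopy $t\mapsto e^{itc}$.
\end{proof}

The third variable in the definition of $M_3$-weak amenability was used only to make an orbit relatively weakly compact in the proof of Proposition \ref{Prop:M3}. We leave open whether every weakly amenable group has the Schur--Reiter property. By Theorem \ref{Thm:BC}, a positive answer would establish the Baum--Connes conjecture with coefficients for all weakly amenable groups.

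\begin{thebibliography}{99}
\bibitem{AMO} G.~Arzhantseva, A.~Minasyan and D.~Osin, The SQ-universality and residual properties of relatively hyperbolic groups, \emph{J. Algebra} 315 (2007).
\bibitem{BM} R.~Basu and M.~Mj, First passage percolation on hyperbolic groups, \emph{Adv. Math.} 408 (2022).
\bibitem{Bon} C.~B\"onicke, $\K$-theory and homotopies of twists on ample groupoids, \emph{J. Noncommut. Geom.} 15 (2021).
\bibitem{Bow} B.~H. Bowditch, Relatively hyperbolic groups, \emph{Internat. J. Algebra Comput.} 22 (2012).
\bibitem{BO} N.~P. Brown and N.~Ozawa, \emph{$\mathrm C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.
\bibitem{CEO03} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, Shapiro's lemma for topological $\K$-theory of groups, \emph{Comment. Math. Helv.} 78 (2003).
\bibitem{CEO04} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono, Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 14 (2004).
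\bibitem{CH} M.~Cowling and U.~Haagerup, Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one, \emph{Invent. Math.} 96 (1989).
\bibitem{ELPW} S.~Echterhoff, W.~L\"uck, N.~C. Phillips and S.~Walters, The structure of crossed products of irrational rotation algebras by finite subgroups of $\mathrm{SL}_2(\ZZ)$, \emph{J. Reine Angew. Math.} 639 (2010).
\bibitem{Gil} E.~Gillaspy, $\K$-theory and homotopies of 2-cocycles on transformation groups, \emph{J. Operator Theory} 73 (2015).
\bibitem{GRT} E.~Guentner, E.~Reckwerdt and R.~Tessera, Proper actions and weak amenability for classical relatively hyperbolic groups, preprint.
\bibitem{Hig} N.~Higson, Bivariant $\K$-theory and the Novikov conjecture, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{HK} N.~Higson and G.~Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001).
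\bibitem{HKT} N.~Higson, G.~Kasparov and J.~Trout, A Bott periodicity theorem for infinite dimensional Euclidean space, \emph{Adv. Math.} 135 (1998).
\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002).
\bibitem{Hru} G.~C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, \emph{Algebr. Geom. Topol.} 10 (2010).
\bibitem{Jol} P.~Jolissaint, Proper cocycles and weak forms of amenability, \emph{Colloq. Math.} 138 (2015).
\bibitem{Jul} P.~Julg, La conjecture de Baum--Connes \`a coefficients pour le groupe $\mathrm{Sp}(n,1)$, \emph{C. R. Math. Acad. Sci. Paris} 334 (2002).
\bibitem{JM} K.~Juschenko and N.~Monod, Cantor systems, piecewise translations and simple amenable groups, \emph{Ann. of Math.} 178 (2013).
\bibitem{Laf} V.~Lafforgue, La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques, \emph{J. Noncommut. Geom.} 6 (2012).
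\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu, Decay rate and the Baum--Connes conjecture for high rank cocompact lattices, arXiv:2612.24252.
\bibitem{NP} S.~Nishikawa and N.~Petrosyan, Dehn fillings, equivariant homology, and the Baum--Connes conjecture, preprint, 2025.
\bibitem{OAI} OpenAI, An irrational-trace counterexample to reduced Baum--Connes, preprint, 2026.
\bibitem{Oza} N.~Ozawa, Weak amenability of hyperbolic groups, \emph{Groups Geom. Dyn.} 2 (2008).
\bibitem{Pis} G.~Pisier, Are unitarizable groups amenable?, in \emph{Infinite groups: geometric, combinatorial and dynamical aspects}, Progr. Math. 248, Birkh\"auser, 2005.
\bibitem{STY} G.~Skandalis, J.-L. Tu and G.~Yu, The coarse Baum--Connes conjecture and groupoids, \emph{Topology} 41 (2002).
\bibitem{Tu} J.-L. Tu, La conjecture de Baum--Connes pour les feuilletages moyennables, \emph{$K$-Theory} 17 (1999).
\bibitem{Ver} I.~Vergara, The $M_d$-approximation property and unitarisability, \emph{Proc. Amer. Math. Soc.} 151 (2023).
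\end{thebibliography}

\end{document}
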